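# An almost polynomial-time approximation scheme for TSP with disjoint neighborhoods, and a QPTAS for non-piercing neighborhoods

Claude

*Autonomous unpublished manuscript*

**Abstract.** In TSP WITH NEIGHBORHOODS (TSPN) we are given $n$ connected regions in the plane, and we seek a shortest closed curve that meets all of them. For pairwise disjoint regions of arbitrary shape, the best published guarantee is a constant factor, and it has been open whether the problem is APX-hard. For every fixed $\epsilon>0$ we give a $(1+\epsilon)$-approximation with running time $n^{O((\log\log n)^3)}\cdot N^{O(1)}$, where $N$ is the input size. We also give a quasi-polynomial time approximation scheme (QPTAS) for non-piercing polygons, which may overlap and include polygonal pseudo-disks. We build on the Voronoi separators that Pilipczuk, van Leeuwen, and Wiese used for packing and covering in planar graphs. The main new ingredient is a way to describe every subproblem of the recursion with only $O(\log n\,(\log\log n)^3)$ bits.

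## 1 Introduction

TSPN was introduced by Arkin and Hassin [2] as a generalization of Euclidean TSP. Given a family $\mathcal R$ of $n$ connected *regions* in the plane, the task is to find a shortest *tour*, that is, a closed curve meeting every region. The problem has an $O(\log n)$-approximation [14]. It is APX-hard when the regions may overlap [6, 20], even if they are segments of almost equal length [10].

Approximation schemes have therefore been sought for restricted families. Polynomial-time schemes (PTASs) are known for disjoint fat regions [15, 7] (see [21] for corrections to [15]), for unit disks and unit squares [4], and for parallel segments of similar length [11]. There is also a PTAS for the related group Steiner tree problem in planar graphs when each group lies on a face [5]. Constant factors are known for arbitrary disks [9] and for pairwise disjoint connected regions [16]. Mitchell [15] asked whether the last case has a PTAS, and Ghaseminia and Salavatipour [11] record that its APX-hardness is still open.

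The obstacle is that a cut through the instance may cross many long, thin regions. Each of them can be visited on either side, and a dynamic program cannot afford to guess where.

**Our contribution.** We assume that each region is a connected union of closed polygons, segments, and points with rational coordinates. The bit size of the input is $N$, and lengths are compared in the real RAM model.

**Theorem 1.** *TSPN with $n$ pairwise disjoint regions has a deterministic $(1+\epsilon)$-approximation algorithm with running time*
$$2^{O(\epsilon^{-2}\lambda\log^3(\lambda/\epsilon))}\cdot N^{O(1)},\qquad\text{where }\lambda=\log(n/\epsilon).$$
*For fixed $\epsilon$ this is $n^{O((\log\log n)^3)}\cdot N^{O(1)}$.*

Thus the problem is not APX-hard unless every problem in NP can be solved in time $N^{O((\log\log N)^3)}$. We do not reach polynomial time, so the existence of a PTAS remains open.

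A family of polygons, possibly with holes, is *non-piercing* if $R\setminus R'$ is connected or empty for all members $R,R'$. As usual we assume general position: two boundaries meet in finitely many points, at which they cross, and no three boundaries share a point. To our knowledge, no ratio better than $O(\log n)$ has been published for this class.

**Theorem 2.** *TSPN with $n$ non-piercing polygons has a deterministic $(1+\epsilon)$-approximation algorithm with running time $2^{\mathrm{poly}(1/\epsilon,\log n)}\cdot N^{O(1)}$.*

Our starting point is the method of Pilipczuk, van Leeuwen, and Wiese [18], which builds on [1, 13, 17]. They form the Voronoi diagram of a small sample of the unknown optimum and cut along a short balanced separator of this diagram. The separator costs little, and it can be guessed because a few objects determine it.

In our setting, the role of the sample is played by the grid squares that the optimum tour visits. We take their Voronoi diagram in an artificial metric in which travel inside a region is almost free. A separator can then cross a region only if that region meets one of the separator's squares. Walking around these squares serves every region that is cut.

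**Lemma 3 (Informal).** *Suppose that the boundary of a subproblem is determined by $\beta$ squares, and that its part of the optimum tour occupies $k$ squares. Buying the perimeters of $O(\sqrt{k+\beta})$ squares splits it into the interiors of these squares and further independent subproblems. Each of the latter occupies at most $k/40$ squares and has a boundary determined by $\beta/4+O(\sqrt{k+\beta})$ squares.*

The recursion has logarithmic depth, so most separators need at least $\log n$ squares to be cheap enough. Naming each square with $\log n$ bits would give only a QPTAS. Instead, we name squares relative to an earlier subproblem. At a depth divisible by $2^s$ we make the boundary $2^s$ times simpler, and can then afford to refer to the subproblem $2^s$ levels higher. Such depths are expensive but rare. Following the binary expansion of the depth, we reach the root after $O(\log\log n)$ references.

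**Related techniques.** Chuzhoy and Ene [8] obtained an $n^{O((\log\log n)^4)}$-time scheme for unweighted independent sets of rectangles. They also simplify boundaries periodically and use a hierarchy of coarse grids, and the general idea of our schedule comes from their work. The fact that a branching point of a Voronoi diagram is determined by a few sites is due to Marx and Pilipczuk [13]; we prove the variant that we need. We use three results without proof: the planar separator theorem [12], Arora's structure theorem [3], and, for Theorem 2 only, a theorem of Raman and Ray [19].

## 2 Proof of the Separator Lemma

In this section we state and prove the formal version of Lemma 3. We first introduce *fences*, which are Voronoi separators that stay valid when the sites shrink. We then find balanced fences and deduce the lemma.

Throughout the section, $G$ is a simple plane triangulation with at least four vertices. Its edges have positive lengths, and different edge sets have different total lengths. We call the faces *triangles* and write $e^*$ for the dual of an edge $e$. Every triangle has zero or two edges leaving a given vertex set $Y$, which gives the following fact.

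$(\ast)$ *The duals of the edges leaving $Y$ form disjoint cycles, and every triangle on these cycles has a vertex in $Y$.*

### 2.1 Basic toolbox

**Voronoi diagrams.** A *site* is a nonempty connected vertex set, equipped with a spanning tree that is fixed once and for all. Let $\mathcal S$ be a family of $k\ge1$ pairwise disjoint sites, with union $V(\mathcal S)$. The *spoke* of a vertex is its shortest path to $V(\mathcal S)$. The spokes and the trees of the sites form a spanning forest $\Phi$ with one tree per site. We root each tree at a fixed vertex of its site.

Let $\Gamma$ be the dual of $G$ without the duals of the edges of $\Phi$. It is connected, because $\Phi$ is acyclic. Its *core* is obtained by repeatedly deleting vertices of degree at most one. A triangle is *branching* for $\mathcal S$ if it has degree three in the core.

**Lemma 4.**

1. *There are $\max(0,2k-4)$ branching triangles.*
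2. *If $k\ge3$, then every tree of $\Phi$ has a vertex on a branching triangle.*
3. *Let $e\notin\Phi$. Then $e^*$ is in the core if and only if either the ends of $e$ lie in different trees, or they lie in the same tree and each side of the cycle in $\Phi+e$ contains the site of another tree.*

*Proof.* If $G$ has $v$ vertices, then $\Gamma$ has $2v-4$ vertices and $(3v-6)-(v-k)$ edges. For $k=1$ it is a tree. For $k\ge2$ the core has $k-2$ more edges than vertices, and all its degrees are two or three. This proves 1.

By $(\ast)$, the edges leaving a tree of $\Phi$ give a cycle of $\Gamma$ whose triangles all touch this tree. For $k\ge3$ the core is connected and is not a cycle, so this cycle contains a branching triangle. This proves 2.

An edge of $\Gamma$ is in the core exactly when it lies on a cycle or is a bridge with a cycle on each side. If the ends of $e$ lie in different trees, then $e^*$ lies on a cycle by $(\ast)$. Otherwise let $C$ be the cycle in $\Phi+e$. Then $e^*$ is a bridge between the triangles on the two sides of $C$. If a side contains another tree, then it contains a cycle of $\Gamma$ by $(\ast)$. Conversely, a cycle of $\Gamma$ on that side is a closed curve that avoids $\Phi$ and has vertices of $G$ on both sides. It therefore separates another tree from $C$, and that tree lies on the same side of $C$ as the curve. This proves 3. ∎

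**Witnesses.** Let $t$ be branching. A *witness* of $t$ consists of the sites at which the spokes of its three vertices end, together with two sites as in Lemma 4(3) for each edge of $t$ whose ends lie in the same tree. A witness has at most nine sites.

**Lemma 5.** *Let $\mathcal W$ be a witness of $t$ for $\mathcal S$. Let $\mathcal S'$ be a family of disjoint sites with $\mathcal W\subseteq\mathcal S'$ and $V(\mathcal S')\subseteq V(\mathcal S)$. Then $t$ is branching for $\mathcal S'$, with the same spokes and the same witness.*

*Proof.* Distances to the union of the sites do not decrease, and the ends of the three spokes remain available. So the spokes do not change, and neither do the paths from the vertices of $t$ to their roots. These paths determine whether an edge of $t$ is in the forest, whether its ends lie in the same tree, and which cycle it closes. Lemma 4(3) now applies to all three edges of $t$, with the sites of $\mathcal W$. ∎

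**Fences.** A *fence* for $\mathcal S$ is a pair $F=(\mathcal B,\mathcal Z)$, where $\mathcal B\subseteq\mathcal S$ and $\mathcal Z$ is a set of branching triangles, each having a witness contained in $\mathcal B$. Its *size* is $|F|=|\mathcal B|+|\mathcal Z|$. Let $X(F)$ consist of $V(\mathcal B)$ and the spokes of all vertices of triangles in $\mathcal Z$. We use three properties.

- **(F1)** The set $X(F)$ is closed under taking parents in $\Phi$, and it avoids the tree of every site outside $\mathcal B$.
- **(F2)** The coordinatewise union of two fences is a fence, and $X(F\cup F')=X(F)\cup X(F')$.
- **(F3)** Given $\mathcal B$ alone, one can list at most $4^{|\mathcal B|}$ candidates for $\mathcal Z$, and compute $X(F)$ for each.

The first two are immediate. For the third, apply Lemma 5 with $\mathcal S'=\mathcal B$, and then Lemma 4(1).

**Lemma 6 (Separator Lemma).** *There is an absolute constant $c$ with the following property. Let $F=(\mathcal B,\mathcal Z)$ be a fence for a family $\mathcal S$ of $k\ge3$ sites, and let $\mathcal I=\mathcal S\setminus\mathcal B$. Then there is a fence $F^*=(\mathcal B^*,\mathcal Z^*)$ of size at most $c\sqrt k$ such that for every component $\Omega'$ of $G-X(F\cup F^*)$:*

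- **(A1)** *at most $|\mathcal I|/40$ sites of $\mathcal I$ lie in $\Omega'$; and*
- **(A2)** *$\Omega'$ is a component of $G-X(F')$ for some fence $F'\subseteq F\cup F^*$ of size at most $|F|/4+c\sqrt k$ that contains every site of $\mathcal B\cup\mathcal B^*$ adjacent to $\Omega'$.*

### 2.2 Balanced fences

We use the following consequence of the Lipton–Tarjan theorem [12]. Every planar graph with $k$ vertices and nonnegative vertex weights has $O(\sqrt k)$ vertices whose removal leaves components with at most $1/80$ of the total weight each.

**Lemma 7.** *Let $k\ge3$, and put nonnegative weights on the sites and the branching triangles. There is a fence $F^*$ of size $O(\sqrt k)$ such that for every component $C$ of $G-X(F^*)$, the sites inside $C$ and the branching triangles with a vertex in $C$ carry at most $1/80$ of the total weight.*

*Proof.* By Lemma 4(2), we can move the weight of each site to a branching triangle that touches its tree. Suppress the vertices of degree two in the core, and apply the separator theorem to the resulting planar multigraph on $2k-4$ vertices. A path in $\Gamma$ between core vertices stays in the core. Hence we obtain a set $\mathcal Z^*$ of $O(\sqrt k)$ branching triangles such that every component of $\Gamma-\mathcal Z^*$ has at most $1/80$ of the weight. Let $\mathcal B^*$ be the union of one witness for each of them, and put $X=X(F^*)$.

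Fix a component $C$ of $G-X$. If a site lies in $C$, then so does its whole tree, by (F1). So it suffices to show that all triangles with a vertex in $C$ lie in one component of $\Gamma-\mathcal Z^*$. Note that a triangle with a vertex outside $X$ is not in $\mathcal Z^*$.

Let $e$ be an edge with an end in $C$. We show that its two triangles are connected in $\Gamma-\mathcal Z^*$. If $e\notin\Phi$, they are adjacent. Otherwise let $Y$ be the vertex set of the subtree of $\Phi$ below $e$. By (F1), $Y$ avoids $X$. The only edge of $\Phi$ leaving $Y$ is $e$. So the cycle through $e^*$ given by $(\ast)$, with $e^*$ removed, is the required path. Going around the vertices of the connected set $C$ completes the proof. ∎

### 2.3 From balanced fences to Lemma 6

Spread one unit of weight evenly over $\mathcal I$, and another over $\mathcal B\cup\mathcal Z$, omitting a unit if its set is empty. Let $F^*$ be given by Lemma 7. Given $\Omega'$, let $C$ be the component of $G-X(F^*)$ that contains it. The weight counted for $C$ is at most $1/40$, which proves (A1).

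Let $F'$ consist of $F^*$, the sites of $\mathcal B$ inside $C$, and the triangles of $\mathcal Z$ with a vertex in $C$. For each such triangle also include a witness contained in $\mathcal B$. Then $|F'|\le|F^*|+10\cdot|F|/40$.

A site of $\mathcal B\setminus\mathcal B^*$ adjacent to $\Omega'$ avoids $X(F^*)$. It therefore lies in $C$ and belongs to $F'$.

It remains to show that every neighbor $v\notin\Omega'$ of $\Omega'$ is in $X(F')$. We have dealt with the case when $v$ is in $X(F^*)$ or in a site of $\mathcal B$. Otherwise $v\in C$, and $v$ is on the spoke of a vertex $u$ of some $t\in\mathcal Z$. By (F1), the part of this spoke from $u$ to $v$ avoids $X(F^*)$. Thus $u\in C$, so $t$ belongs to $F'$ and $v\in X(F')$. ∎

## 3 An approximation scheme for disjoint regions

In this section we prove Theorem 1. We assume that $\epsilon$ is below a suitable absolute constant. It suffices to achieve the ratio $1+O(\epsilon)$.

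**Reduction to a grid.** By Lemma 15 in the appendix, we may assume that $\mathrm{OPT}>0$. The same lemma lets us try polynomially many scalings and origins, so that in one trial $n/\epsilon\le\mathrm{OPT}\le2n/\epsilon$ and an optimum tour lies within distance $O(n/\epsilon)$ of the origin. We analyze this trial.

Enlarge each region to its closed $\ell_\infty$-neighborhood of a radius at most $1/2$, small enough that the regions remain disjoint. Each region is now the closure of its connected interior. A curve *serves* a region if it passes within distance $2$ of it. A closed curve serving all regions can be turned into a tour of the original instance at an extra cost of $6n=O(\epsilon)\mathrm{OPT}$.

Choose $L$ so that $2^L$ is a sufficiently large constant multiple of $n/\epsilon$. A *cell* is a square of side $2^j$, for $0\le j\le L$, with corners in $2^j\mathbb Z^2$. Cells of side one are *pixels*. A region *meets* a cell if their interiors intersect.

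For each region choose an *anchor*: a pixel that it meets and that contains a point of the optimum tour. The centers of the anchors have a tour of length at most $\mathrm{OPT}+2n$.

**Theorem 8 (Arora [3]).** *Suppose that a set of pixel centers has a tour of length $\ell\le2^L$. After translating it by a suitable vector from $\{0,\dots,2^L-1\}^2$, it has a polygonal tour of length at most $(1+\epsilon)\ell$ that crosses the boundary of each cell at most $\tau=O(1/\epsilon)$ times.*

This is Arora's structure theorem without the portal requirement. His lower bound on distances between points serves to bound the number of crossings with grid lines by a constant times the length, and this bound holds for pixel centers.

We try all translations, and fix the right one and its tour $T$. After an arbitrarily small perturbation, $T$ avoids integer points and crosses grid lines transversally. It has length $|T|\le(1+O(\epsilon))\mathrm{OPT}$ and passes through every anchor. We consider only cells and points in the box $[-2^{L+2},2^{L+2}]^2$, which contains $T$.

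Call a pixel *visited* if $T$ enters it. The grid lines cut $T$ into *fragments*, and we start $T$ at the end of a fragment. The *arcs* of a set $U$ of pixels are the maximal subcurves of $T$ that consist of fragments in $U$ and do not pass through the starting point.

**The auxiliary graph.** Take the arrangement of the grid lines meeting the box and the lines supporting the edges of the regions. The vertices of $G$ are the faces of this arrangement, and two faces are adjacent if they share an edge. Add edges to make $G$ a simple plane triangulation. It has size $\mathrm{poly}(N,1/\epsilon)$.

We identify each region and each cell with the set of faces that it contains. These sets are connected in $G$, so cells can serve as sites. Cells that share part of a side are adjacent in $G$.

Give the $i$th edge of $G$ length $2^{-i}$ if both its ends lie in one region, and length $1+2^{-i}$ otherwise. Different edge sets then have different lengths. Moreover, we have the following.

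**(R)** *If a region meets a site, then the spoke of every vertex of the region stays inside the region.*

Indeed, such a spoke has length less than one, and the regions are disjoint.

**Parameters.** Let $D=3L$. Let $K$ be the least power of two above $C_0\,\epsilon^{-1}D\log D$, where $C_0$ is a large constant. For $d\ge1$ let $2^{\nu(d)}$ be the largest power of two dividing $d$, and put $\nu(0)=0$. For $0\le d\le D$ define
$$f(d)=\max_{d\le e\le D}2^{\nu(e)-(e-d)},\qquad q_d=K/f(d).$$
We have $2^{\nu(d)}\le f(d)\le D$ and $f(d+1)\le2f(d)$. Also $\sum_df(d)\le2\sum_e2^{\nu(e)}=O(D\log D)$. Hence
$$\frac{C_0}{\epsilon}\le q_d\le\frac K{2^{\nu(d)}},\qquad q_{d+1}\ge\frac{q_d}2,\qquad\sum_{d=0}^D\frac1{q_d}=O(\epsilon).\tag{1}$$
By the choice of $C_0$, every $q_d$ exceeds any constant multiple of $\tau$ that we need. For a power of two $\rho\ge1$ and a point $z$, let $[z]_\rho$ be a fixed nearest point of the lattice $(\rho/K^2)\mathbb Z^2$.

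**Description of the algorithm.** A *task* is a pair $(\mathcal A,\Pi)$, where $\mathcal A\subseteq\mathcal R$ and $\Pi$ is a multiset of unordered pairs of points. A *solution* has one curve joining each pair, and these curves must together serve $\mathcal A$.

An *elementary curve* is either a segment between two points of $K^{-2}\mathbb Z^2$, or a *loop*. A loop starts at such a point in a cell, goes straight to the lower left corner of the cell, walks around the cell, and returns. The *elementary task* of such a curve consists of all regions that it serves and its pair of ends. The empty task also counts as elementary.

A task $(\mathcal A,\Pi)$ is a *combination* of three tasks $(\mathcal A_i,\Pi_i)$ if both of the following hold:

- $\mathcal A\subseteq\mathcal A_1\cup\mathcal A_2\cup\mathcal A_3$.
- The pairs of $\Pi_1,\Pi_2,\Pi_3$ can be arranged, each used once, into chains joining the pairs of $\Pi$, with one chain per pair.

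Concatenating solutions of the three tasks along these chains then solves $(\mathcal A,\Pi)$.

**Lemma 9.** *In time $K^{O(\tau K\log D)}N^{O(1)}$ one can compute a family $\mathbb A$ of tasks, each with $O(\tau K)$ pairs, with the following property. Some task $(\mathcal R,\{\{p,p\}\})$ is obtained from elementary tasks by a tree of combinations within $\mathbb A$. This tree has height at most $K^4$, and its elementary curves have total length at most $(1+O(\epsilon))|T|$.*

The algorithm keeps the shortest known solution of every task in $\mathbb A$, starting from the elementary curves. In each of $K^4$ rounds it tries all combinations, finding the chains by brute force. It discards solutions longer than $2^L$ and segments of length zero inside longer curves, so stored solutions have polynomial size. Finally, it returns the best solution of a task of the form $(\mathcal R,\{\{p,p\}\})$.

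Since $\tau K=O(\epsilon^{-2}L\log L)$, Lemma 9 implies Theorem 1. The rest of the section proves this lemma.

**The decomposition.** We define a tree of *nodes*. It depends on $T$ and is used only in the analysis. A node $A$ has:

- a *frame* $Q(A)$, which is a cell or the whole plane;
- a *resolution* $\rho(A)\ge1$, which is a power of two; and
- a fence $F(A)=(\mathcal B(A),\mathcal Z(A))$ and a component $\Omega(A)$ of $G-X(F(A))$.

Let $U(A)$ be the set of visited pixels in the frame that intersect $\Omega(A)$. We refer to its arcs as the arcs of $A$. The *inner cells* $\mathcal I(A)$ are the cells of side $\rho(A)$ that contain a pixel of $U(A)$. Let $\mathcal R(A)$ be the set of regions contained in $Q(A)\cap\Omega(A)$. The anchor of each such region is in $U(A)$.

With $c_1=6c$, a node of depth $d$ will satisfy the following invariants.

- **(N1)** It has between $1$ and $q_d^2$ inner cells, all contained in $Q(A)\cap\Omega(A)$.
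- **(N2)** $F(A)$ is a fence for $\mathcal S(A)=\mathcal B(A)\cup\mathcal I(A)$, and $|F(A)|\le c_1q_d$.
- **(N3)** A visited pixel of the frame that shares a side with a pixel of $U(A)$ is in $U(A)$ or in a cell of $\mathcal B(A)$.

By (N3), every arc of $A$ ends at the starting point of $T$, on the boundary of the frame, or on the boundary of a cell of $\mathcal B(A)$. So $A$ has $O(\tau q_d)$ arcs, which is at most $q_d^2/8$.

The root has the whole plane as its frame, the empty fence, and the smallest resolution giving at most $q_0^2$ inner cells.

Consider a node $A$ of depth $d$, and write $\rho=\rho(A)$ and $q=q_d$. If $|\mathcal I(A)|\le q$, put $F^*=(\mathcal I(A),\emptyset)$. Otherwise let $F^*$ be given by Lemma 6 for $\mathcal S(A)$ and $F(A)$; here $|\mathcal S(A)|\le2q^2$. The inner cells belonging to $F^*$ are the *wall cells*, and there are $O(q)$ of them. Put $F^+=F(A)\cup F^*$. By (F1), every other inner cell lies in a single component of $G-X(F^+)$. The node has two kinds of children.

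- Every component $\Omega'$ of $G-X(F^+)$ containing an inner cell gives an *outer child*. It has the same frame as $A$, the component $\Omega'$, and the fence from (A2).
- If $\rho>1$, every wall cell gives an *interior child*. It has this cell as its frame, the empty fence, and the component $V(G)$.

The resolution of a child is the smallest power of two that is at least $\max(1,\rho/K^3)$ and gives at most $q_{d+1}^2$ inner cells.

**Claim 10.** *All nodes satisfy (N1)–(N3), and the depth of the tree is less than $D$.*

*Proof.* The root satisfies the invariants. Let $A'$ be a child of a node $A$ that satisfies them. The set $U(A')$ consists of the pixels of $U(A)$ in the inner cells inside $\Omega'$, or in the chosen wall cell. By (A1), it occupies at most $\max(1,q^2/40)$ cells of side $\rho$. If $\rho>1$, it therefore occupies at most $\max(4,q^2/10)\le q_{d+1}^2$ cells of side $\rho/2$. Hence $\rho(A')\le\max(1,\rho/2)$, and (N1) follows.

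For an interior child, (N2) and (N3) are trivial. For an outer child we have $V(\mathcal S(A'))\subseteq V(\mathcal S(A))$. By Lemma 5, its fence remains a fence for $\mathcal S(A')$, with the same set $X$. The size of this fence is at most
$$c_1q/4+c\sqrt2\,q\le c_1q/2\le c_1q_{d+1}.$$
This proves (N2).

For (N3), take a visited pixel of the frame that shares a side with a pixel of $U(A')$. By (N3) for $A$, it lies in a site of $\mathcal S(A)$, and this site is adjacent to $\Omega'$ or contained in it. If the site belongs to $F^+$, then it belongs to $\mathcal B(A')$ by (A2). Otherwise it is an inner cell inside $\Omega'$, so the pixel is in $U(A')$.

The resolution equals one after at most $L$ steps. From then on, each step divides the number of inner cells by at least $40$. For small $\epsilon$ we have $K^2\le40^L$, so the depth is at most $2L$. ∎

**Claim 11.** *Every region of $\mathcal R(A)$ meets a wall cell or belongs to $\mathcal R(A')$ for an outer child $A'$.*

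*Proof.* Let $R\in\mathcal R(A)$ meet no wall cell. As $R\subseteq\Omega(A)$, it avoids $X(F(A))$, and hence all sites of $F^+$. It meets an inner cell, namely the one containing its anchor. If a spoke of $F^*$ entered $R$, then by (R) it would stay in $R$, and so $R$ would meet a site of $F^*$. Thus $R$ avoids $X(F^+)$. It is connected, so it lies in the component containing that inner cell. ∎

**From nodes to tasks.** The task of $A$ is $(\mathcal R(A),\Pi(A))$. Here $\Pi(A)$ contains the pair $\{[y]_{\rho(A)},[z]_{\rho(A)}\}$ for every arc of $A$ with ends $y,z$. The task of the root has the form required in Lemma 9.

Order the components of $G-X(F^+)$ by their first vertex in a fixed ordering of $V(G)$. For a set $\mathcal Y$ of wall cells, let $\mathcal R(A,\mathcal Y,j)$ consist of the regions of $\mathcal R(A)$ that meet a cell of $\mathcal Y$ or lie in one of the first $j$ components.

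Cut the arcs of $A$ at the boundaries of the wall cells. This gives $O(\tau q)$ pieces. Adjacent inner cells outside the wall lie in the same component. Hence the pieces are exactly the arcs of the children and, if $\rho=1$, the fragments in wall cells.

We assemble the task of $A$ from the empty task as follows. In the first three steps, each combination simply unites the lists of pairs, and the current set of regions has the form $\mathcal R(A,\mathcal Y,j)$.

1. Process the wall cells one at a time, adding each to $\mathcal Y$.
   - If $\rho>1$, add the task of the interior child together with a loop around the cell. Base the loop at $[z]_\rho$, where $z$ is an end of a piece in the cell. A region meeting the cell either lies in it and belongs to the child, or meets its boundary and is served by the loop.
   - If $\rho=1$, add one by one the segments $[y]_1[z]_1$ for the fragments in the pixel, where $y,z$ are the ends of the fragment. Each of these segments serves all regions meeting the pixel.
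2. Add the tasks of the outer children in order, increasing $j$. By Claim 11, the set of regions becomes $\mathcal R(A)$.
3. If $\rho>1$, then for every end $z$ of an arc of a child $A'$, add the *connector* segment from $[z]_\rho$ to $[z]_{\rho(A')}$.
4. Concatenate the pairs in the order of the pieces along $T$, inserting each loop at its base point. This gives $\Pi(A)$.

Every intermediate task has $O(\tau K)$ pairs. Each node needs $O(K^2)$ combinations, so the whole tree of combinations has height at most $K^4$.

**Approximation factor analysis.**

**Claim 12.** *The elementary curves used have total length at most $(1+O(\epsilon))|T|$.*

*Proof.* Every fragment is replaced exactly once, by a segment that is longer by at most $2/K^2$. There are $O(|T|)$ visited pixels, and hence $O(\tau|T|)$ fragments. These segments therefore have total length $(1+O(\epsilon))|T|$.

Loops and connectors occur only at nodes with $\rho(A)>1$. For such a node of depth $d$, put $\kappa(A)=q_d\,\rho(A)$. It has $O(q_d)$ loops of length at most $7\rho(A)$, and $O(K^2)$ connectors of length at most $2\rho(A)/K^2$. They cost $O(\kappa(A))$ in total.

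Call such a node *tight* if $U(A)$ occupies more than $q_d^2$ cells of side $\rho(A)/2$. Let $\ell(A)$ be the total length of its arcs. A curve of length $\ell$ enters at most $4(\ell/s+1)$ cells of side $s$. For a tight node this gives
$$q_d^2<\frac{8\ell(A)}{\rho(A)}+4\cdot\frac{q_d^2}{8},\qquad\text{so}\qquad\kappa(A)\le\frac{16\,\ell(A)}{q_d}.$$
Nodes of equal depth have disjoint sets of pixels. By (1), the sum of $\kappa$ over the tight nodes is at most $16|T|\sum_d1/q_d=O(\epsilon)|T|$.

By the minimality of the resolution, a node with resolution above one that is not tight has a parent $A$, and its resolution is $\rho(A)/K^3$. The node $A$ has at most $K^2$ children. So the values of $\kappa$ on its non-tight children sum to at most
$$K^2\cdot K\cdot\rho(A)/K^3\le\kappa(A)/2.$$
It follows that the sum of $\kappa$ over all nodes with resolution above one is at most twice the sum over the tight nodes. ∎

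**Running time analysis.** It remains to list all tasks used above without knowing $T$. Let $P(A)$ be the set of points occurring in $\Pi(A)$. The *record* of $A$ is the triple $(\rho(A),\mathcal B(A),P(A))$.

Each arc of $A$ is connected and lies in at most $K^2$ inner cells. Consequently:

**(P)** *All inner cells of $A$ lie within distance $2K^2\rho(A)$ of $P(A)$.*

**Claim 13.** *A list containing the records of all nodes can be computed in time $K^{O(\tau K\log D)}$.*

*Proof.* We build one list for each depth. The root has $2^{O(L)}K^{O(1)}$ possible records.

Let $A$ have depth $d\ge1$. Put $g=2^{\nu(d)}$, and let $B$ be its ancestor at depth $d-g$. Then
$$K^{-3g}\rho(B)\le\rho(A)\le\rho(B).$$
Every point of $P(A)$ belongs to $(\rho(A)/K^2)\mathbb Z^2$ and lies in an inner cell of $B$. Every cell of $\mathcal B(A)$ either belongs to $\mathcal B(B)$, or is a subcell of an inner cell of $B$ and has side at least $\rho(A)$.

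Suppose that the record of $B$ and the value $\rho(A)$ are given. By (P), there are $K^{O(g)}$ candidates for each of these points and cells. By (N2) and (1), the number of points and cells to choose is $O(\tau q_d)=O(\tau K/g)$. Therefore each record in the list for depth $d-g$ gives $K^{O(\tau K)}$ candidates for depth $d$.

The binary expansion of $d-g$ has one fewer nonzero digit than that of $d$. After at most $\log D+1$ such steps we reach depth zero, which gives the bound. ∎

Given the record of $A$, the task of $A$ and all its intermediate tasks are determined by the following choices.

- The frame, the component $\Omega(A)$, and the index $j$. There are $\mathrm{poly}(N,1/\epsilon)$ possibilities.
- The $O(K)$ wall cells and their subset $\mathcal Y$. By (P), there are $K^{O(K)}$ possibilities.
- The triangles of $F(A)$ and of $F^+$. The sites of both fences are known at this point, so by (F3) there are $2^{O(K)}$ possibilities.
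- A list of $O(\tau K)$ pairs of points. These points lie in inner cells and belong to $(\rho(A)/K^5)\mathbb Z^2$, so by (P) there are $K^{O(\tau K)}$ possibilities.

Let $\mathbb A$ contain the elementary tasks and all tasks arising from these choices, over all listed records. Together with Claim 12, this proves Lemma 9 and Theorem 1. ∎

## 4 A QPTAS for non-piercing regions

In this section we prove Theorem 2. Property (R) fails for overlapping regions, so we replace the Voronoi diagram by a planar support. Here the definition of a non-piercing family also applies to compact connected regions bounded by finitely many disjoint Jordan curves.

**Theorem 14 (Raman and Ray [19]).** *Let $\mathcal P$ and $\mathcal Q$ be finite non-piercing families in the plane, jointly in general position. There is a planar graph with vertex set $\mathcal Q$ in which, for every $R\in\mathcal P$, the members of $\mathcal Q$ intersecting $R$ induce a connected subgraph.*

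We use the reduction to a grid from Section 3, without enlarging the regions. We move the origin slightly so that no edge of a region lies on a grid line.

Let $\mathcal I$ be a set of cells of equal size. We claim that there is a planar graph $H$ on $\mathcal I$ in which cells sharing a side are adjacent, and the cells met by any one region induce a connected subgraph.

To see this, place a tiny disk on each shared side, away from the boundaries of all regions. Adding these disks to $\mathcal R$ keeps the family non-piercing. Shrink the cells by a generic amount, so small that each still intersects its disks and the regions that it met. The shrunken cells are pairwise disjoint, and each disk intersects exactly two of them. Theorem 14 now gives $H$.

**The decomposition.** Put $q_d=K$ for all $d$. A node now consists of a set $U(A)$ of visited pixels, a resolution, and a set $\mathcal R(A)$ of regions whose anchors are in $U(A)$. The root has all visited pixels and all regions. Resolutions and inner cells are defined as before.

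If a node has at most $K$ inner cells, all of them are wall cells. Otherwise we apply the separator theorem to the graph $H$ on its inner cells. This gives $O(K)$ wall cells whose removal leaves components with at most $1/40$ of the inner cells each.

Each component gives an outer child. It receives the pixels of $U(A)$ in the component, and the regions of $\mathcal R(A)$ that meet the component but no wall cell. If $\rho(A)>1$, each wall cell gives an interior child, which receives the pixels of $U(A)$ and the regions of $\mathcal R(A)$ inside that cell.

A region that meets no wall cell meets only one component, and that component contains its anchor. Thus the invariant on anchors is preserved, and the conclusion of Claim 11 holds.

**Approximation factor analysis.** The depth is less than $D$, as before. Each step cuts the arcs at $O(\tau K)$ new points. So every node has $O(\tau KD)$ arcs and pieces, which is at most $K^2/8$. Also $\sum_d1/q_d=O(\epsilon)$. The assembly of tasks and the proof of Claim 12 therefore apply unchanged.

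**Running time analysis.** Every set of regions used at a node is determined by its history: for the node and each ancestor, the inner cells, the wall cells, the components, and the choices of children and components made. There are $2^{O(DK^2L)}$ histories. There are also $2^{O(K^2L)}$ lists of $O(K^2)$ pairs of lattice points.

We put all resulting tasks, together with the elementary ones, into $\mathbb A$ and run the same dynamic program. It takes time $2^{\mathrm{poly}(1/\epsilon,\log n)}N^{O(1)}$, which proves Theorem 2. ∎

## References

1. A. Adamaszek, S. Har-Peled, A. Wiese. Approximation schemes for independent set and sparse subsets of polygons. *J. ACM*, 2019.
2. E. M. Arkin, R. Hassin. Approximation algorithms for the geometric covering salesman problem. *Discrete Appl. Math.*, 1994.
3. S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. *J. ACM*, 1998.
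4. S. Bandyapadhyay, K. Clinch, W. Lochet, D. Lokshtanov, S. Saurabh, J. Xue. PTASes for Euclidean TSP with unit disk and unit square neighborhoods. SODA 2025.
5. M. Bateni, E. D. Demaine, M. Hajiaghayi, D. Marx. A PTAS for planar group Steiner tree via spanner bootstrapping and prize collecting. STOC 2016.
6. M. de Berg, J. Gudmundsson, M. J. Katz, C. Levcopoulos, M. H. Overmars, A. F. van der Stappen. TSP with neighborhoods of varying size. *J. Algorithms*, 2005.
7. T.-H. H. Chan, S. H.-C. Jiang. Reducing curse of dimensionality: improved PTAS for TSP (with neighborhoods) in doubling metrics. SODA 2016.
8. J. Chuzhoy, A. Ene. On approximating maximum independent set of rectangles. FOCS 2016.
9. A. Dumitrescu, C. D. Tóth. Constant-factor approximation for TSP with disks. arXiv:1506.07903.
10. K. Elbassioni, A. V. Fishkin, R. Sitters. Approximation algorithms for the Euclidean traveling salesman problem with discrete and continuous neighborhoods. *Int. J. Comput. Geom. Appl.*, 2009.
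11. B. Ghaseminia, M. R. Salavatipour. A PTAS for travelling salesman problem with neighbourhoods over parallel line segments of similar length. SoCG 2025; arXiv:2504.02190.
12. R. J. Lipton, R. E. Tarjan. A separator theorem for planar graphs. *SIAM J. Appl. Math.*, 1979.
13. D. Marx, M. Pilipczuk. Optimal parameterized algorithms for planar facility location problems using Voronoi diagrams. ESA 2015.
14. C. S. Mata, J. S. B. Mitchell. Approximation algorithms for geometric tour and network design problems. SoCG 1995.
15. J. S. B. Mitchell. A PTAS for TSP with neighborhoods among fat regions in the plane. SODA 2007; arXiv:1703.01646.
16. J. S. B. Mitchell. A constant-factor approximation algorithm for TSP with pairwise-disjoint connected neighborhoods in the plane. SoCG 2010.
17. N. H. Mustafa, R. Raman, S. Ray. Quasi-polynomial time approximation scheme for weighted geometric set cover on pseudodisks and halfspaces. *SIAM J. Comput.*, 2015.
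18. M. Pilipczuk, E. J. van Leeuwen, A. Wiese. Quasi-polynomial time approximation schemes for packing and covering problems in planar graphs. arXiv:1807.07626.
19. R. Raman, S. Ray. Constructing planar support for non-piercing regions. *Discrete Comput. Geom.*, 2020.
20. S. Safra, O. Schwartz. On the complexity of approximating TSP with neighborhoods and related problems. *Comput. Complexity*, 2006.
21. S. Spirkl. The guillotine approach for TSP with neighborhoods revisited. arXiv:1312.0378.

## Appendix A: Locating the optimum

The following lemma is a version of a localization argument of Mitchell [15]. It does not assume that the regions are disjoint. A *corner* is an input vertex or the common point of two nonparallel input edges. There are $O(N^2)$ corners.

**Lemma 15.** *Either some corner lies in all regions, or $2^{-\mathrm{poly}(N)}\le\mathrm{OPT}\le2^{\mathrm{poly}(N)}$ and some optimum tour passes within distance $9\,\mathrm{OPT}$ of a corner.*

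*Proof.* If the regions have a common point, then the lexicographically smallest one is a corner. Assume that they have none. The smallest axis-parallel square intersecting all regions then has positive side, which is at most $\mathrm{OPT}$. Once we select a suitable triangle, segment, or point in each region, this side is the value of a rational linear program of polynomial size. This gives the lower bound, and the upper bound is clear.

Take an optimum tour $T_0$ and the disk of radius $9\,\mathrm{OPT}$ around one of its points. Suppose that this disk contains no corner. The edges intersecting $T_0$ then form chords of the disk, any two of which are equal or disjoint. Every region either contains $T_0$ or has an edge intersecting it. There are at least two different chords, since otherwise the regions would have a common point.

Each chord passes within $\mathrm{OPT}/2$ of the center, so both of its circular arcs exceed a third of the circle. Hence, among any three chords, one separates the other two, and the chords are linearly ordered. Let $p,p'$ be points of $T_0$ on the first and the last chord. The segment $pp'$ intersects all regions and $2|pp'|\le\mathrm{OPT}$. Traversing it twice is therefore an optimum tour.

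Slide this segment parallel to itself, keeping its ends on the same two edges. Its length is an affine function of the displacement, so we can choose a direction in which it does not increase. Stop when the segment first contains a corner. Until then it continues to intersect the same edges, and its end $p$ stays in the same regions. We obtain an optimum tour through a corner. ∎
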